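\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Nbhd}{Nbhd}

\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\restrict}{\upharpoonright}
\newcommand{\eqcf}{\equiv_{\mathrm{cf}}}
\newcommand{\trileq}{\trianglelefteq}

\title{Forbidden butterflies in $\beta\omega\setminus\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

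\begin{document}

\begin{abstract}
We prove it consistent with ZFC that $\beta\om\setminus\{p\}$ and
$\om^*\setminus\{p\}$ are both normal for some point $p$ of
$\om^*=\beta\om\setminus\om$. The point is a selective ultrafilter that
is not a butterfly point: any two closed sets that accumulate at it have
other points in common. This answers a question of Hart and van Mill.
It also shows that the classical consequence of CH that every point of
$\om^*$ is a non-normality point cannot be proved in ZFC.

In the other direction, we show in ZFC that every point of $\om^*$ with a
cofinally rectangular local base is a butterfly point.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A point $p$ of a space $X$ is a \emph{non-normality point} if
$X\setminus\{p\}$ is not normal. It is an old problem whether every point
of $\om^*=\beta\om\setminus\om$ is a non-normality point of $\om^*$, or at
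least of $\beta\om$. Under CH the answer is yes, by work of
Gillman~\cite{gillman}, Rajagopalan~\cite{rajagopalan}, and
Warren~\cite{warren}. In ZFC it is known for special points, such as the
limit points of countable discrete subsets of $\om^*$~\cite{bs}. The general
problem is Question~13 of Hart and van Mill's list~\cite{hvm}, where
further special cases, due to Gryzlov and Logunov, are cited.

Call a closed set $K$ a \emph{wing} at $p$ if $p$ is a nonisolated point
of $K$. A \emph{butterfly point} is a point with two wings that have
nothing else in common. In a compactum (that is, a compact Hausdorff
space), every non-normality point is a butterfly point. Be\v slagi\'c and
van Douwen~\cite{bvd} showed it consistent with any cardinal arithmetic that
all points of $\om^*$ are butterfly points, and Question~14 of~\cite{hvm}
asks whether there can be an exception. The closest earlier results that we
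know are that $\om^*\setminus\{p\}$ can be $C^*$-embedded in $\om^*$ for all
$p$~\cite{dkm}, or for exactly the non-P-points~\cite{dow}. These exclude
a butterfly whose two wings cover $\om^*$, but they do not exclude thinner
wings.

We prove that there can be an exception. Every model of CH has a
cofinality-preserving extension with a selective ultrafilter $p$ that is
not a butterfly point, so that $\om^*\setminus\{p\}$ and
$\beta\om\setminus\{p\}$ are normal. Thus, for both spaces, the
non-normality problem is independent of ZFC.

Our ZFC result uses an idea of Milovich~\cite{milovich}: present a
neighborhood filter, up to cofinal equivalence, as a product of directed
sets, and recover the sides of this ``rectangle'' in the space, as escape
sequences and free sequences. In section~\ref{rect}, we use it to show
that the two sides of a rectangle give two wings. The short side produces a
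convergent sequence, and an escape sequence along it cuts out a second wing.
A separate argument handles linearly ordered local bases in $\om^*$.
The point we build has escape sequences of two
different lengths, as the rectangle $\om_1\times\om_2$ does, but no sequence
of the shorter length converges to it.

In section~\ref{conditions}, we define a forcing that adds $\om_2$ subsets
of $\om$, which decrease modulo a filter with $\aleph_1$ generators.
In section~\ref{words}, we use a Hales--Jewett theorem to show that each
cut $\de\leq\om_2$ of this sequence carries a selective ultrafilter $q_\de$.
In section~\ref{wings}, we prove that the $q_\de$ converge to
$p=q_{\om_2}$, and that every wing at $p$ contains $q_\de$ for almost all
$\de$ of cofinality $\om_1$. Any two wings therefore meet outside $p$.

\section{Rectangles and wings}\label{rect}

For $A\subseteq\om$, let $A^*$ be the set of nonprincipal ultrafilters
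that contain $A$.

\begin{lemma}\label{normal}
If $p\in\om^*$ is not a butterfly point of $\om^*$, then
$\om^*\setminus\{p\}$ and $\beta\om\setminus\{p\}$ are normal, and
$\om^*\setminus\{p\}$ is $C^*$-embedded in $\om^*$.
\end{lemma}
\begin{proof}
Suppose that $p$ is an accumulation point of $A\subseteq\beta\om$, and let
$A'\subseteq\om^*$ be the set of all accumulation points of $A$. Then $A'$
is a wing. Otherwise, some closed neighborhood $U$ of $p$ would meet $A'$
only in $p$, and any countably infinite subset of $A\cap U$ would converge
to $p$, which is impossible in $\beta\om$.

Now let $X$ be $\om^*$ or $\beta\om$, and let $A$ and $B$ be disjoint
relatively closed subsets of $X\setminus\{p\}$. If both accumulated at $p$,
then $A'$ and $B'$ would be wings meeting only in $p$. Hence, $A$ and $B$
have disjoint closures in the compactum $X$. All three conclusions follow.
\end{proof}

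\begin{remark}
In~\cite{hvm}, $p$ is called a butterfly point if $A'\cap B'=\{p\}$ for some
disjoint $A$ and $B$. By the first paragraph of the proof, the two
definitions agree in $\om^*$.
\end{remark}

We follow~\cite{milovich} for the next few notions.

\begin{definition}\
\begin{itemize}
\item $\Nbhd(p,X)$ is the neighborhood filter of $p$, ordered by
$\supseteq$. Its cofinality is the character $\chi(p,X)$.
\item $D\eqcf E$ means that the directed sets $D$ and $E$ embed as cofinal
subsets of a common preorder.
\item If $D$ has no maximum, then $\add(D)$ is the least size of an
unbounded subset of $D$. Both $\add$ and $\cf$ are invariants of $\eqcf$.
\item $D$ is \emph{cofinally scalene} if $D\eqcf\prod S$ for some set $S$ of
infinite regular cardinals, and \emph{cofinally rectangular} if $S$ can be
taken finite.
\item An \emph{escape sequence} at $p$ is a decreasing transfinite sequence
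of neighborhoods of $p$ whose intersection is not a neighborhood of $p$.
\item A transfinite sequence of points is \emph{free} if each initial
segment and its complementary tail have disjoint closures.
\end{itemize}
\end{definition}

\begin{lemma}\label{short}
Suppose that $p$ is a nonisolated point of a compactum $X$ and that
$\ka=\add(\Nbhd(p,X))<\chi(p,X)$. If some $\ka$-sequence in
$X\setminus\{p\}$ converges to $p$, then $p$ is a butterfly point.
\end{lemma}
\begin{proof}
Let $(x_i:i<\ka)$ be the sequence and set $K_i=\overline{\{x_j:j<i\}}$.
Fewer than $\ka$ neighborhoods of $p$ intersect in a neighborhood, so
$p\notin K_i$. Thus, $(X\setminus K_i:i<\ka)$ is an escape sequence at $p$.
By convergence, the closure of the whole sequence is
$K=\{p\}\cup\bigcup_{i<\ka}K_i$, and $K$ is a wing.

Choose closed neighborhoods $V_i\subseteq X\setminus K_i$ of $p$, and set
$H=\bigcap_{i<\ka}V_i$. Then $H\cap K=\{p\}$. If $p$ were isolated in $H$,
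then $\{p\}$ would be an intersection of $\ka$ neighborhoods, and compactness
would give $\chi(p,X)\leq\ka$. So $H$ is a second wing.
\end{proof}

\begin{theorem}\label{rectwings}
Suppose that $X$ is a compactum and $\Nbhd(p,X)\eqcf\ka\times E$, where
$\ka$ is infinite and regular, $E$ is directed and has no maximum, and
$\ka<\add(E)$. Then $p$ is a butterfly point.
\end{theorem}
\begin{proof}
We have $\add(\Nbhd(p,X))=\ka<\cf(E)\leq\chi(p,X)$, so it is enough to find
a convergent sequence as in Lemma~\ref{short}.
Let $\trileq$ be a preorder in which $\Nbhd(p,X)$ and $\ka\times E$ are both
cofinal. Let $U(i,e)$ be the closure of
$$\bigcup\{V\in\Nbhd(p,X):(i,e)\trileq V\}.$$
These closed neighborhoods decrease in both variables. Every neighborhood of
$p$ contains one of them, because $U(i,e)\subseteq W$ whenever $W$ is a
closed neighborhood and $W\trileq(i,e)$.

Set $H_i=\bigcap_{e\in E}U(i,e)$. If $H_i=\{p\}$, then, by compactness,
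every neighborhood of $p$ contains some $U(i,e)$ with this fixed $i$. Since
$\ka<\add(E)$, any $\ka$ neighborhoods would then contain a common one,
which is false. So we may choose $x_i\in H_i\setminus\{p\}$ for each $i<\ka$.
As $x_j\in U(i,e)$ for all $j\geq i$, the sequence converges to $p$.
\end{proof}

The theorem needs both sides: the last point of $\om_1+1$ is not a butterfly
point. In $\om^*$, the order of $\om$ makes up for the missing side. The
following may be folklore.

\begin{theorem}\label{linear}
If $p\in\om^*$ and $\Nbhd(p,\om^*)$ is cofinally equivalent to a regular
cardinal, then $p$ is a butterfly point.
\end{theorem}
\begin{proof}
Let $(T_\al:\al<\ka)$ be a $\subseteq^*$-decreasing sequence generating $p$
modulo finite sets. Let $r_\al(n)$ be the least element of $T_\al$ above
$n$, and let $l_\al(n)$ be the greatest element of $T_\al\cup\{0\}$ below
$n$ (for $n>0$). These maps are finite-to-one, so $x_\al=r_\al(p)$ and
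$y_\al=l_\al(p)$ lie in $T_\al^*$. Hence, both sequences converge to $p$.

Fix $\al$. Choose $T\in p$ consisting of every third element of a tail of
$T_\al$, and set
$$R=\bigcup_{n\in T}(n,r_\al(n)],\qquad L=\bigcup_{n\in T}[l_\al(n),n).$$
The sets $R$, $L$, and $T$ are pairwise disjoint. If $\beta\leq\al$, then
$l_\al(n)\leq l_\beta(n)<n<r_\beta(n)\leq r_\al(n)$ for almost all $n$, so
$R\in x_\beta$ and $L\in y_\beta$. Therefore, the closures of initial
segments of the two sequences miss each other and miss $p$. By convergence,
the closures of the whole sequences are wings that meet only in $p$.
\end{proof}

\begin{corollary}\label{scalene}
Every point of $\om^*$ with a cofinally scalene neighborhood filter is a
butterfly point.
\end{corollary}
\begin{proof}
Let the filter be cofinally equivalent to $\prod S$, and set $\ka=\min S$.
Use Theorem~\ref{linear} if $S=\{\ka\}$. Otherwise, use
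Theorem~\ref{rectwings} with $E=\prod(S\setminus\{\ka\})$.
\end{proof}

\section{Triangular conditions}\label{conditions}

The rest of the paper proves the following theorem.

\begin{theorem}\label{main}
Every model of CH has a cofinality-preserving forcing extension in which
$\mathfrak c=\aleph_2$ and there are distinct selective ultrafilters $p$ and
$q_\de$, for $\de<\om_2$, with these properties.
\begin{enumerate}
\item The sequence $(q_\de:\de<\om_2)$ converges to $p$ in $\om^*$.
\item For every wing $K\subseteq\om^*$ at $p$, there is a club
$C\subseteq\om_2$ such that $q_\de\in K$ for all $\de\in C$ of cofinality
$\om_1$.
\end{enumerate}
\end{theorem}

From now on, the ground model $V$ satisfies CH, and $\infty$ denotes its
$\om_2$. We will add a function $g\colon\om_2\times\om\to2$. Elements of
$\om_2\times\om$ are called \emph{bits}. A condition describes countably
many rows of $g$ in terms of a sequence of ordinal ``letters.'' The letter
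$\ga$ at level $n$ says, of the finitely many rows in play there, that those
below $\ga$ have a $1$ at $n$ and the others have a $0$.

For ordinal-valued functions $x$ and $x'$ with the same domain, write
$x\sim_\al x'$ if $\min(x(n),\al)=\min(x'(n),\al)$ for all $n$.

\begin{definition}
A \emph{condition} $c$ consists of
\begin{itemize}
\item a countable (possibly empty) set $s\subseteq\om_2$, its \emph{support};
\item an infinite set $B\subseteq\om$ of \emph{levels};
\item finite \emph{alphabets} $F(n)$, for $n\in B$, such that
$\infty\in F(n)\subseteq s\cup\{\infty\}$ and each $\al\in s$ lies in all but
finitely many $F(n)$;
\item a continuous map $\Phi$ from $\Sigma=\prod_{n\in B}F(n)$ to
$2^{s\times\om}$.
\end{itemize}
For all $x,x'\in\Sigma$ and $\al\in s$, we require:
\begin{enumerate}
\item[(C1)] if $x\sim_{\al+1}x'$, then $\Phi(x)(\al,m)=\Phi(x')(\al,m)$ for
all $m<\om$;
\item[(C2)] if $n\in B$ and $\al\in F(n)$, then $\Phi(x)(\al,n)=1$ if and
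only if $\al<x(n)$.
\end{enumerate}
We attach the superscript $c$ to these objects when necessary, and write
$[c]$ for the compact set $\Phi[\Sigma]$.
\end{definition}

The letters can be read off from the bits. If $h$ is a $2$-valued function
whose domain includes $s^c\times\om$, define $\rho^c(h)\in\Sigma^c$ by
$$\rho^c(h)(n)=\min\{\ga\in F^c(n):\ga=\infty\text{ or }h(\ga,n)=0\}.$$
Each value $\rho^c(h)(n)$ depends on finitely many bits of $h$, and
$\rho^c(\Phi^c(x))=x$ by (C2). For $\ga\in s^c\cup\{\infty\}$, set
$$Z^c_\ga(h)=\{n\in B^c:\rho^c(h)(n)=\ga\}.$$

\begin{definition}
The forcing $\mbP$ is the set of conditions, where $d\leq c$ means that
$s^d\supseteq s^c$, $B^d\subseteq B^c$, and some
$\psi\colon\Sigma^d\to\Sigma^c$ satisfies, for all $y\in\Sigma^d$,
\begin{enumerate}
\item[(O1)] $\Phi^d(y)\restrict(s^c\times\om)=\Phi^c(\psi(y))$;
\item[(O2)] $\psi(y)(n)=y(n)$ whenever $n\in B^d$ and
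$y(n)\in s^c\cup\{\infty\}$.
\end{enumerate}
\end{definition}

Witnesses compose, so $\leq$ is transitive. The witness is necessarily
$\psi=\rho^c\circ\Phi^d$. In particular, it is continuous, and, by (C1),
\begin{equation}\label{tri}
y\sim_\al y'\ \Rightarrow\ \psi(y)\sim_\al\psi(y')\qquad(\al\leq\infty).
\end{equation}
By (O2), $F^d(n)\cap s^c\subseteq F^c(n)$ for $n\in B^d$, and
\begin{equation}\label{mono}
Z^d_\ga(h)\subseteq Z^c_\ga(h)\qquad(h\in[d],\ \ga\in s^c\cup\{\infty\}).
\end{equation}

\begin{remark}
Triangular maps as in (C1) are a familiar way to present iterated Sacks
forcing~\cite{kanovei,cp}. Here the rows are also tied together by (C2).
The purpose of (O2) is to keep the sets $Z^c_\ga$ nested. It blocks the kind
of argument by which countably many generic reals destroy
P-points~\cite{cg}.
\end{remark}

\begin{definition}Let $c$ be a condition.
\begin{itemize}
\item If $A\subseteq B^c$, the set $B^c\setminus A$ is infinite, and
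$\sigma\in\prod_{n\in A}F^c(n)$, then $c[\sigma]$ is the condition with
support $s^c$, levels $B^c\setminus A$, the same alphabets at those levels,
and map $z\mapsto\Phi^c(\sigma\cup z)$.
\item Such a $\sigma$ is a \emph{stem of length $k$} if $A$ consists of the
first $k$ levels of $c$.
\item $d\leq_kc$ means that $d\leq c$ and that $d$ and $c$ have the same
first $k$ levels, with the same alphabets there.
\item $c$ \emph{fixes} a bit in $s^c\times\om$ if all members of $[c]$ agree
on it.
\end{itemize}
\end{definition}

Clearly $c[\sigma]\leq c$. Suppose that $\psi$ witnesses $d\leq c$ and that
$\tau$ and $\sigma$ are stems of $d$ and $c$. If $\psi(y)\supseteq\sigma$ for
all $y\supseteq\tau$, and no level of $d[\tau]$ is in $\dom\sigma$, then
$d[\tau]\leq c[\sigma]$. We will use this observation without comment. For
example, by (O2), $d\leq_kc$ implies $d[\sigma]\leq c[\sigma]$ for all stems
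$\sigma$ of length $k$.

\begin{lemma}\label{dense}Let $c\in\mbP$.
\begin{enumerate}
\item For each $\de<\om_2$, some $d\leq c$ has $\de$ in all of its alphabets.
\item For each finite set of bits, some $d\leq c$ fixes all of them.
\item For each $k$, the conditions $c[\sigma]$, where $\sigma$ is a stem of
length $k$, are predense below $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\de\in s^c$, take $c[\sigma]$ for a long enough stem $\sigma$.
Otherwise, keep the levels of $c$ and add $\de$ to the support and to every
alphabet. Let $\psi(y)(n)$ be the least element of $F^c(n)$ that is
$\geq y(n)$. Define $\Phi^d(y)$ to be $\Phi^c(\psi(y))$ on the old rows, and
set $\Phi^d(y)(\de,n)=1$ exactly when $n\in B^c$ and $\de<y(n)$. Rounding up
preserves each $\sim_\al$, which gives (C1). For $\al\in F^c(n)$, we have
$\al<\psi(y)(n)$ if and only if $\al<y(n)$, which gives (C2). The map $\psi$
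witnesses $d\leq c$.

(2) Use (1) to put the relevant rows in the support. By continuity, passing
to a long enough stem then fixes the bits.

(3) Let $\psi$ witness $d\leq c$. By continuity, if $\tau$ is a long enough
stem of $d$, then all $\psi(y)$ with $y\supseteq\tau$ extend a single stem
$\sigma$ of length $k$, and $d[\tau]\leq c[\sigma]$.
\end{proof}

\begin{lemma}\label{step}
If $\sigma$ is a stem of $c$ of length $k$ and $e\leq c[\sigma]$, then
$d[\sigma]=e$ for some $d\leq_kc$.
\end{lemma}
\begin{proof}
Let $\psi$ witness $e\leq c[\sigma]$. Give $d$ the support $s^e$ and the
levels $\dom\sigma\cup B^e$, with the alphabets of $c$ on $\dom\sigma$ and
those of $e$ on $B^e$. For each stem $\tau$ of $c$ of length $k$ and each
$z\in\Sigma^e$, set
$$
\Phi^d(\tau\cup z)(\al,m)=
\begin{cases}
\Phi^c(\tau\cup\psi(z))(\al,m)&\text{if }\al\in s^c,\\
\Phi^e(z)(\al,m)&\text{if }\al\in s^e\setminus s^c.
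\end{cases}
$$
This map is continuous, and it satisfies (C1) by \eqref{tri}. The only
nontrivial case of (C2) is $n\in B^e$ and $\al\in F^e(n)\cap s^c$. In that
case $\al\in F^c(n)$, so, by (C2) for $c$, the value of
$\Phi^c(\tau\cup\psi(z))(\al,n)$ does not depend on $\tau$. For
$\tau=\sigma$ it equals $\Phi^e(z)(\al,n)$, so (C2) for $e$ applies.
Finally, $\tau\cup z\mapsto\tau\cup\psi(z)$ witnesses $d\leq_kc$, and
$d[\sigma]=e$.
\end{proof}

\begin{lemma}[Fusion]\label{fusion}
Let $D_m$, for $m<\om$, be open and dense below $c$. There is $d\leq c$ such
that $d[\sigma]\in D_m$ whenever $\sigma$ is a nonempty stem of $d$ and
$m\leq\max\dom\sigma$.
\end{lemma}
\begin{proof}
We build $c=c_0\geq_0c_1\geq_1c_2\geq_2\cdots$ and $n_0<n_1<\cdots$ so that
the first $k$ levels of $c_k$ are $n_0,\dots,n_{k-1}$. By bookkeeping, we
also choose an increasing sequence of finite sets $E_k\subseteq s^{c_k}$
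whose union is $s=\bigcup_ks^{c_k}$.

Given $c_k$, choose a level $n_k$ of $c_k$, beyond the first $k$, such that
$E_k\subseteq F^{c_k}(n_k)$. Remove the other levels below $n_k$, apart from
the first $k$, by assigning the letter $\infty$ to them. Then apply
Lemma~\ref{step} once for each stem of length $k+1$. We obtain
$c_{k+1}\leq_kc_k$, with next level $n_k$ and the same alphabet there, such
that for each stem $\sigma$ of length $k+1$,
\begin{equation}\label{stage}
c_{k+1}[\sigma]\text{ lies in }\textstyle\bigcap_{m\leq n_k}D_m
\text{ and fixes every bit in }E_k\times k.
\end{equation}

Give $d$ the support $s$, the levels $n_k$, and the alphabets
$F^{c_k}(n_k)$. Each $\al\in s$ lies in almost all of these alphabets. For
$x\in\Sigma^d$, let $x^j\in\Sigma^{c_j}$ agree with $x$ at
$n_0,\dots,n_{j-1}$ and equal $\infty$ elsewhere. By \eqref{stage}, for
$j>k$, the restriction of $\Phi^{c_j}(x^j)$ to $E_k\times k$ is independent
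of $j$ and depends only on $x(n_0),\dots,x(n_k)$. So the pointwise limit
$\Phi^d(x)=\lim_j\Phi^{c_j}(x^j)$ exists and is continuous in $x$. It
inherits (C1) and (C2) from the $c_j$, since $x\sim_\al y$ implies
$x^j\sim_\al y^j$.

Fix $k$. Since $[c_k]$ is closed, it contains
$\Phi^d(x)\restrict(s^{c_k}\times\om)$, so $\rho^{c_k}\circ\Phi^d$ satisfies
(O1). If $n\in B^d$ and $x(n)\in s^{c_k}\cup\{\infty\}$, then, for large $j$,
$$\rho^{c_k}(\Phi^d(x))(n)=\rho^{c_k}(\Phi^{c_j}(x^j))(n)=x^j(n)=x(n)$$
by (O2) for $c_j\leq c_k$. Thus, $d\leq_kc_k$ for all $k$. The conclusion
follows from \eqref{stage}, because $d[\sigma]\leq c_{k+1}[\sigma]$ for
stems of length $k+1$.
\end{proof}

\begin{definition}
Let $\de<\om_2$.
\begin{itemize}
\item $\mbP_\de$ is the set of conditions with support contained in $\de$.
\item For an ordinal-valued function $y$, let $y^{\de}$ be the result of
replacing every value $\geq\de$ by $\infty$.
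\item $c\restrict\de\in\mbP_\de$ has support $s^c\cap\de$, levels $B^c$,
alphabets $(F^c(n)\cap\de)\cup\{\infty\}$, and map
$x\mapsto\Phi^c(x)\restrict((s^c\cap\de)\times\om)$.
\end{itemize}
\end{definition}

By (C1), the map $y\mapsto y^\de$ witnesses $c\leq c\restrict\de$. If
$c\leq c_0\in\mbP_\de$, then $c\restrict\de\leq c_0$, by restricting the
witness to $\Sigma^{c\restrict\de}\subseteq\Sigma^c$. By CH,
$|\mbP_\de|\leq\aleph_1$ and $|\mbP|=\aleph_2$.

The next lemma is the reason that wings will meet. Whenever the rows below
$\de$ give up a level at which they all had the value $1$, we can put the
letter $\de$ there.

\begin{lemma}[Amalgamation]\label{amalgam}
Suppose that $\de<\om_2$ lies in all alphabets of $c$, that
$d\in\mbP_\de$, and that $d\leq c\restrict\de$. Then there is $a\leq c,d$
such that, for all $h\in[a]$,
$$Z^{c\restrict\de}_\infty(h)\setminus Z^d_\infty(h)\subseteq Z^c_\de(h).$$
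\end{lemma}
\begin{proof}
Let $\psi$ witness $d\leq c\restrict\de$. Give $a$ the support
$s^d\cup s^c$, the levels $B^d$, and the alphabets
$(F^d(n)\cap\de)\cup(F^c(n)\setminus\de)$. If $y\in\Sigma^a$, then
$y^\de\in\Sigma^d$. Define $\theta(y)\in\Sigma^c$ by
$$
\theta(y)(n)=
\begin{cases}
y(n)&\text{if }n\in B^d\text{ and }y(n)\geq\de,\\
\min(\psi(y^\de)(n),\de)&\text{otherwise.}
\end{cases}
$$
In the first case $y^\de(n)=\infty$, so $\psi(y^\de)(n)=\infty$ by (O2).
Hence, $\theta(y)\sim_\de\psi(y^\de)$. It follows from (C1) and (O1) that
$\Phi^d(y^\de)$ and $\Phi^c(\theta(y))$ agree on their common rows, which
are those in $s^c\cap\de$. Let $\Phi^a(y)$ be their union. This is
continuous in $y$.

We check (C1). Suppose that $y\sim_{\al+1}z$. If $\al<\de$, then
$y^\de\sim_{\al+1}z^\de$, and (C1) for $d$ applies. If $\al\geq\de$, then
$y^\de=z^\de$, so $\theta(y)\sim_{\al+1}\theta(z)$, and (C1) for $c$ applies.

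For rows below $\de$, (C2) follows from (C2) for $d$. Let $n\in B^d$ and
$\al\in(F^c(n)\cap s^c)\setminus\de$. If $y(n)\geq\de$, then
$\theta(y)(n)=y(n)$. If $y(n)<\de$, then $\theta(y)(n)\leq\de\leq\al$.
Either way, $\al<\theta(y)(n)$ if and only if $\al<y(n)$, so (C2) holds.

The map $y\mapsto y^\de$ witnesses $a\leq d$. To see that $\theta$ witnesses
$a\leq c$, it remains to check (O2). This is immediate if $y(n)\geq\de$.
If $y(n)\in s^c\cap\de$, then $\psi(y^\de)(n)=y(n)$ by (O2) for $\psi$.

Finally, let $h=\Phi^a(y)$. Then $\rho^c(h)=\theta(y)$,
$\rho^d(h)=y^\de$, and $\rho^{c\restrict\de}(h)=\psi(y^\de)$. If
$n\notin Z^d_\infty(h)$, then the second case in the definition of $\theta$
applies. If also $n\in Z^{c\restrict\de}_\infty(h)$, then
$\theta(y)(n)=\min(\infty,\de)=\de$.
\end{proof}

\begin{corollary}\label{cc}
$\mbP$ has the $\aleph_2$-chain condition.
\end{corollary}
\begin{proof}
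Let conditions $c_\de$ be given for all $\de<\om_2$ of cofinality $\om_1$.
Extending them, we may assume that $\de$ lies in all alphabets of $c_\de$.
The support of $c_\de\restrict\de$ is bounded in $\de$. By Fodor's lemma and
CH, $c_\de\restrict\de$ is the same for stationarily many $\de$. Among these,
choose $\ga<\de$ with $c_\ga\in\mbP_\de$. Then
$c_\ga\leq c_\ga\restrict\ga=c_\de\restrict\de$, so $c_\ga$ and $c_\de$ are
compatible by Lemma~\ref{amalgam}.
\end{proof}

\section{Words and ultrafilters}\label{words}

Let $G$ be $\mbP$-generic over $V$. By Lemma~\ref{dense}, each bit is fixed
by some member of $G$. Let $g\colon\om_2\times\om\to2$ collect the values.

\begin{remark}\label{transfer}
If $c\in G$, then, on any finite subset of $s^c\times\om$, the function $g$
agrees with some $h\in[c]$ from $V$: take an extension of $c$ in $G$ that
fixes those bits. So $g$ has every property of finitely many bits that is
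shared by all members of $[c]$. In particular, \eqref{mono} holds for $h=g$
when $d\in G$, and so does the inclusion in Lemma~\ref{amalgam} when
$a\in G$. Also, by Lemma~\ref{dense}(3), if $c\in G$, then $c[\sigma]\in G$
for exactly those stems $\sigma$ that are contained in $\rho^c(g)$.
\end{remark}

\begin{lemma}\label{preserve}
$\mbP$ preserves cofinalities and is $\om^\om$-bounding, and
$\mathfrak c\leq\aleph_2$ in $V[G]$.
\end{lemma}
\begin{proof}
Given a name $\dot f$ for an $\om$-sequence of ordinals, apply
Lemma~\ref{fusion} to the sets of conditions that decide $\dot f(m)$. The
resulting $d$ forces each $\dot f(m)$ into a finite set from $V$. Hence,
$\mbP$ is $\om^\om$-bounding, and uncountable cofinalities stay uncountable.
With Corollary~\ref{cc}, this shows that all cofinalities are preserved.
If $\dot f$ names a real and $d\in G$, then its value is determined by $g$,
by $d$, and by the countable table of decisions made by the $d[\sigma]$.
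There are only $\aleph_2$ conditions and tables.
\end{proof}

\begin{definition}
In $V[G]$, write $Z^c_\ga$ for $Z^c_\ga(g)$. For $\ga\leq\infty$, let $q_\ga$
be the family of subsets of $\om$ that include $Z^c_\ga$ for some $c\in G$
with $\ga\in s^c\cup\{\infty\}$. Set $p=q_\infty$.
\end{definition}

To prove that these are ultrafilters, we need the Carlson--Simpson
theorem~\cite{cs} for growing alphabets; see~\cite{hm,karagiannis}. Using
such a partition theorem to control the reals added by countably many
coordinates goes back to Laver's work on products of Sacks
forcing~\cite{laver}. We include the usual ultrafilter proof. The facts
about compact semigroups that it uses are in~\cite[Chapters 1, 2, and 4]{hs}.

A \emph{left variable word} over $L$ is a word over $L\cup\{\ast\}$ that
begins with the new symbol $\ast$. If $v$ is one, then $v(a)$ is the result of
replacing every $\ast$ by $a$.

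\begin{lemma}\label{hj}
Let $L_0\subseteq L_1\subseteq\cdots$ be nonempty finite sets with union $L$.
For every $2$-coloring of the nonempty words over $L$, there are a nonempty
word $t$ and left variable words $v_0,v_1,\ldots$ such that all the words
$$t\,v_0(a_0)\cdots v_{m-1}(a_{m-1})\qquad(m<\om,\ a_i\in L_i)$$
have the same color.
\end{lemma}
\begin{proof}
Let $W\subseteq S$ be the semigroups of nonempty words over $L$ and over
$L\cup\{\ast\}$, and let $R\subseteq S$ be the set of left variable words.
Extend concatenation to $\beta S$ by declaring $A\in uu'$ if
$\{w:w^{-1}A\in u'\}\in u$, where $w^{-1}A=\{w':ww'\in A\}$. Then
$\overline R$ is a closed right ideal. Substitution of $a\in L$ extends to a
continuous homomorphism $h_a\colon\beta S\to\beta W$ that fixes $\beta W$.

Choose an idempotent $u$ in a minimal left ideal $J$ of $\beta W$. The
compact semigroup $\overline Ru$ contains an idempotent $r$, and we have
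$r\in\overline R$ and $ru=r$. So $h_a(r)=h_a(r)u$ is an idempotent in $J$.
Every idempotent of a minimal left ideal is a right identity for it, so
$uh_a(r)=u$. Unwinding the definition of the product, we obtain the following.
For each $H\in u$ with $H\subseteq W$, and each $m$, there are $t'\in H$ and
$v'\in R$ such that $t'v'(a)\in H$ for all $a\in L_m$.

Let $A\in u$ be a color class, and set $A^\star=\{w\in A:w^{-1}A\in u\}$.
Since $u$ is idempotent, $A^\star\in u$, and $w^{-1}A^\star\in u$ for all
$w\in A^\star$. Apply the previous paragraph to $H=A^\star$ to get $t_0$ and
$v'_0$. At stage $m>0$, apply it to the intersection of the sets
$w^{-1}A^\star$, where $w$ ranges over the finitely many words
$t_0v'_0(a_0)\cdots t_{m-1}v'_{m-1}(a_{m-1})$ with $a_i\in L_i$. This gives
$t_m$ and $v'_m$ such that $wt_m$ and $wt_mv'_m(a)$ lie in $A^\star$ for all
those $w$ and all $a\in L_m$. Take $t=t_0$ and $v_m=v'_mt_{m+1}$.
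\end{proof}

\begin{theorem}\label{ultra}
For each $\ga\leq\infty$, $q_\ga$ is a selective ultrafilter in $V[G]$.
\end{theorem}
\begin{proof}
By \eqref{mono}, the generators of $q_\ga$ form a directed family. They are
nonempty. Indeed, given $d\leq c$, choose $n$ with $\ga\in F^d(n)$ and a stem
$\tau$ of $d$ with $\tau(n)=\ga$; then $d[\tau]$ forces
$n\in Z^d_\ga\subseteq Z^c_\ga$. Since $Z^c_\ga\subseteq B^c$, and it is dense
to remove any finite set of levels, $q_\ga$ is a proper filter that contains
the cofinite sets.

Let $\dot Y$ name a subset of $\om$, and let $c\in\mbP$. We will find
$e\leq c$ forcing that $Z^e_\ga$ is contained in $\dot Y$ or disjoint from it.
By Lemmas~\ref{dense} and~\ref{fusion}, there is $d\leq c$ with
$\ga\in s^d\cup\{\infty\}$, and with levels $n_0<n_1<\cdots$, such that
$d[\sigma]$ decides ``$n_k\in\dot Y$'' for each stem $\sigma$ of length
$k+1$. Passing to $d[\tau]$ for a suitable stem $\tau$, we may assume that
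$\ga$ lies in all alphabets of $d$.

Set $L_m=\bigcap_{i\geq m}F^d(n_i)$. These finite sets increase, and their
union is $L=s^d\cup\{\infty\}$. For a finite or infinite word $w$ over $L$,
let $\bar w(n_i)$ be the least element of $F^d(n_i)$ that is $\geq w_i$. Color
each word $w$ of length $k$ according to how $d[\overline{w\ga}]$ decides
``$n_k\in\dot Y$.'' Here $w\ga$ is $w$ followed by the letter $\ga$. Let
$t,v_0,v_1,\ldots$ be given by Lemma~\ref{hj}, and let $k_m\geq m$ be the
length of $tv_0\cdots v_{m-1}$.

Give $e$ the support $s^d$ and the levels $n_{k_m}$, with alphabet $L_m$ at
$n_{k_m}$. For $y\in\Sigma^e$, write $a_m=y(n_{k_m})$ and set
$$\psi(y)=\overline{t\,v_0(a_0)\,v_1(a_1)\cdots},\qquad
\Phi^e(y)=\Phi^d(\psi(y)).$$
The map $\psi$ is continuous and preserves each $\sim_\al$, so (C1) holds.
Since $v_m$ begins with $\ast$ and $L_m\subseteq F^d(n_{k_m})$, we have
$\psi(y)(n_{k_m})=y(n_{k_m})$. This gives (C2) and (O2), so $e\leq d$.

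Suppose that $e\in G$ and $n_{k_m}\in Z^e_\ga$. Let $\tau$ be the stem of $e$
of length $m+1$ contained in $\rho^e(g)$. Its letters are
$a_0,\dots,a_{m-1},\ga$ for some $a_i\in L_i$, and $e[\tau]\in G$. We have
$e[\tau]\leq d[\overline{w\ga}]$ for $w=t\,v_0(a_0)\cdots v_{m-1}(a_{m-1})$.
So the color of $w$ determines whether $n_{k_m}$ is in $\dot Y^G$. All these
words have the same color, so $e$ is as desired, and $q_\ga$ is an
ultrafilter.

To see that it is a P-point, let $c$ force that $\dot Y_m\in\dot q_\ga$ for
all $m$, where $\ga\in s^c\cup\{\infty\}$. By \eqref{mono}, the set $D_m$ of
$d\leq c$ forcing $Z^d_\ga\subseteq\dot Y_m$ is open and dense below $c$.
Take $d$ as in Lemma~\ref{fusion}. Since
$Z^{d[\sigma]}_\ga=Z^d_\ga\setminus\dom\sigma$, the condition $d$ forces
$Z^d_\ga\subseteq^*\dot Y_m$ for all $m$.

Finally, consider a partition of $\om$ into finite intervals in $V[G]$. By
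Lemma~\ref{preserve}, there is $f\in V$ such that $f(n)$ bounds the interval
containing $n$. By density, some $c\in G$ satisfies $f(n)<n'$ for all $n<n'$
in $B^c$. Then $B^c\in q_\ga$ meets each interval at most once. So $q_\ga$ is
both a P-point and a Q-point, that is, selective.
\end{proof}

\section{Wings that must meet}\label{wings}

In $V[G]$, set $N_\al=\{n:g(\al,n)=1\}$ for $\al<\om_2$.

\begin{lemma}\label{converge}
For $\al<\om_2$ and $\ga\leq\infty$, we have $N_\al\in q_\ga$ if and only if
$\al<\ga$. Moreover, $(q_\de:\de<\om_2)$ converges to $p$.
\end{lemma}
\begin{proof}
Choose $c\in G$ with $\al,\ga\in s^c\cup\{\infty\}$. Almost all
$n\in Z^c_\ga$ have $\al\in F^c(n)$. For these $n$, (C2) says that
$n\in N_\al$ if and only if $\al<\ga$.

For convergence, let $c\in G$ and $s^c\subseteq\de<\om_2$. We show that
$Z^c_\infty\in q_\de$. Choose $d\in G$ with $\de\in s^d$ and $d\leq c$, and
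let $\psi$ be the witness. Suppose that $y\in\Sigma^d$ and $y(n)=\de$. We have
$y\sim_\de y^\de$, and $\psi(y^\de)(n)=\infty$ by (O2). By \eqref{tri},
$\psi(y)(n)\geq\de$. The only such element of $F^c(n)$ is $\infty$. By
Remark~\ref{transfer}, $Z^d_\de\subseteq Z^c_\infty$.
\end{proof}

In particular, the $q_\ga$ are distinct, and so are the $N_\al$, whence
$\mathfrak c=\aleph_2$. The terms $q_{\de+1}$ form a free sequence. We now
show that every wing catches almost all terms whose index has cofinality
$\om_1$. The effect is modeled on Ostaszewski's space~\cite{ostaszewski}, in
which any two closed noncompact sets meet.

\begin{theorem}\label{catch}
If $K\subseteq\om^*$ is a wing at $p$ in $V[G]$, then there is a club
$C\subseteq\om_2$ in $V$ such that $q_\de\in K$ for all $\de\in C$ of
cofinality $\om_1$.
\end{theorem}
\begin{proof}
Let $c_0\in G$ force that $\dot K$ is a wing at $\dot p$, where
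$\dot K^G=K$. We work in $V$.

Each $c\leq c_0$ forces that some $u\in\dot K$ contains $Z^c_\infty$ and
differs from $\dot p$. Such a $u$ omits $Z^e_\infty$ for some $e\in\dot G$.
By \eqref{mono}, we can therefore choose $f(c)\leq c$ such that
\begin{equation}\label{hit}
f(c)\Vdash\bigl(Z^c_\infty\setminus Z^{f(c)}_\infty\bigr)^*\cap\dot K
\neq\varnothing.
\end{equation}
Let $C$ be the set of $\de<\om_2$ such that $c_0\in\mbP_\de$, and such that
$f(c)\in\mbP_\de$ whenever $c\leq c_0$ and $c\in\mbP_\ga$ for some $\ga<\de$.
Since each $\mbP_\ga$ has size at most $\aleph_1$, the set $C$ is a club.

Fix $\de\in C$ of cofinality $\om_1$. We claim that $c_0$ forces
$\dot q_\de\in\dot K$. Suppose not. Since $\dot K$ is forced to be closed,
\eqref{mono} gives $c\leq c_0$ with $\de\in s^c$ such that
\begin{equation}\label{miss}
c\Vdash(Z^c_\de)^*\cap\dot K=\varnothing.
\end{equation}
Extending $c$, we may assume that $\de$ lies in all of its alphabets. We have
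$c\restrict\de\leq c_0$, and the countable support of $c\restrict\de$ is
bounded in $\de$. Hence, $d=f(c\restrict\de)$ is in $\mbP_\de$.
Lemma~\ref{amalgam} now provides $a\leq c,d$ that forces
$$Z^{c\restrict\de}_\infty\setminus Z^d_\infty\subseteq Z^c_\de.$$
By \eqref{hit}, $a$ forces that $(Z^c_\de)^*$ meets $\dot K$. This
contradicts \eqref{miss}.
\end{proof}

Theorem~\ref{main} now follows from Lemmas~\ref{preserve}
and~\ref{converge} and Theorems~\ref{ultra} and~\ref{catch}.

\begin{corollary}\label{answer}
It is consistent with ZFC that there is a selective ultrafilter $p$ with the
following properties.
\begin{enumerate}
\item Any $\aleph_1$ wings at $p$ intersect in a wing. In particular, $p$ is
not a butterfly point of $\om^*$.
\item $\om^*\setminus\{p\}$ and $\beta\om\setminus\{p\}$ are normal, and
$\beta(\om^*\setminus\{p\})=\om^*$.
\end{enumerate}
\end{corollary}
\begin{proof}
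In the model of Theorem~\ref{main}, any $\aleph_1$ clubs in $\om_2$ intersect
in a club, which has unboundedly many points of cofinality $\om_1$. So any
$\aleph_1$ wings share unboundedly many $q_\de$, and these converge to $p$.
This proves (1). Lemma~\ref{normal} gives (2).
\end{proof}

Because of the CH results quoted in section~\ref{intro}, the value
$\mathfrak c=\aleph_2$ is the least possible. We can also compare $p$ with
the rectangles of section~\ref{rect}. By~\cite[Section 2]{milovich}, a
point of cofinal type $\om_1\times\om_2$ has escape sequences of the regular
lengths $\om_1$ and $\om_2$ and no others.

\begin{corollary}
In $V[G]$, the infinite regular lengths of escape sequences at $p$ in $\om^*$
are exactly $\om_1$ and $\om_2$. However, no $\om_1$-sequence in
$\om^*\setminus\{p\}$ converges to $p$, and $\Nbhd(p,\om^*)$ is not cofinally
scalene.
\end{corollary}
\begin{proof}
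The complements of the sets $\overline{\{q_\ga:\ga<\de\}}$ form an escape
sequence of length $\om_2$, so $\chi(p,\om^*)=\aleph_2$. This rules out
greater regular lengths. Since $p$ is a P-point, it rules out length $\om$ as
well, and $\add(\Nbhd(p,\om^*))\geq\om_1$. If this additivity were $\om_2$,
then $p$ would be a butterfly point by Theorem~\ref{linear}. So it is $\om_1$,
which yields an escape sequence of that length. The remaining claims follow
from Lemma~\ref{short} and Corollary~\ref{scalene}.
\end{proof}

Our point makes both punctured spaces normal, so it does not decide whether
one can be normal without the other, which is also asked in~\cite{hvm}.
We close with two further questions.

\begin{question}
Can $\om^*\setminus\{p\}$ be normal for a point $p$ that is not a P-point?
\end{question}

\begin{question}
Is a non-butterfly point of $\om^*$ consistent with $\mathfrak c>\aleph_2$?
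\end{question}

\end{document}
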